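\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The first moment of class group twists of a spinor $L$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the first moment of the spinor $L$-function of a Siegel cusp form twisted by class group characters, averaged over imaginary quadratic fields of discriminant of size $X$. The main term has order $X$ and the error term is $O(X^{13/14+\eps})$.
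\end{abstract}

\maketitle

\section{Introduction}
The characters of the class groups of imaginary quadratic fields give a natural family of twists of any $L$-function. For forms on $GL_2$ the first moment of this family is understood, by work of Duke--Friedlander--Iwaniec \cite{DFI2} for Eisenstein series and of Michel--Venkatesh \cite{MV} for cusp forms. We consider the next symplectic case, that of a Siegel cusp form of degree two. Here the order of magnitude of the first moment appears to have been unknown, even on average over the field. We prove an asymptotic formula for this average.

Let $F$ be a cuspidal Hecke eigenform of weight $k$ for $Sp_4(\Z)$. Let $-d<0$ be a fundamental discriminant with class number $h(d)$. A character $\Lambda$ of its class group defines a theta series $\theta_\Lambda$ of weight one, and $L(s,F\times\theta_\Lambda)$ has degree $8$ and conductor $d^4$. Put
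\begin{equation}
\mathcal L(d)=\frac1{h(d)}\sum_\Lambda L(\tfrac12,F\times\theta_\Lambda).
\end{equation}
Throughout, $W$ is a smooth real function supported in $[1/2,3]$, with Mellin transform $\widetilde W$ and $C^{18}$-norm $\|W\|$. A star restricts a sum to fundamental discriminants.

\begin{theorem}\label{thm:moment}
Suppose that $F$ is not a Saito--Kurokawa lift. Then for $X\ge10$,
\begin{equation}\label{eq:moment}
\sumstar_d\mathcal L(d)W(d/X)=c_F\widetilde W(1)X+O_{F,\eps}(\|W\|X^{13/14+\eps}),
\end{equation}
where $c_F>0$ is the constant \eqref{eq:cF} predicted by the recipe of \cite{CFKRS}. Moreover,
\begin{equation}\label{eq:sharp}
\sumstar_{d\le X}\mathcal L(d)=c_FX+O_{F,\eps}(X^{1-1/266+\eps}).
\end{equation}
\end{theorem}

The upper bound $O(X)$ is a consequence of Rankin--Selberg theory and the formula of Furusawa--Morimoto \cite{FM}. The best lower bound we know of is $X^{1/2-\eps}$. It is due to J\"a\"asaari--Lester--Saha \cite[Corollary 1.1]{JLS}, who show for even $k$ that $\mathcal L(d)$ is somewhat larger than $d^{-1/2}$ for $X^{1-\eps}$ values $d\asymp X$. By \eqref{eq:sharp}, every interval $[X,X+X^{1-1/300}]$ with $X$ large contains a $d$ with $\mathcal L(d)\ge c_F/2$.

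Theorem \ref{thm:moment} comes from a result on the Fourier coefficients of $F=\sum_Ta_F(T)e(\tr TZ)$. We identify $T=\left(\begin{smallmatrix}m&r/2\\r/2&n\end{smallmatrix}\right)$ with the binary form $[m,r,n]$, denote its $SL_2(\Z)$-class by $[T]$, and set
\begin{equation}
D_T=4mn-r^2,\qquad b_F(T)=a_F(T)(\det T)^{3/4-k/2},\qquad\kappa=\frac{(8\pi)^{2k}}{96\,(2k-2)!}.
\end{equation}
Inner products of Siegel forms are taken with respect to the invariant probability measure.

\begin{theorem}\label{thm:coeff}
Let $F,F'$ be cuspidal Hecke eigenforms of weight $k$ for $Sp_4(\Z)$, possibly equal and possibly lifts. Then for $X\ge10$,
\begin{equation}\label{eq:coeff}
\sumstar_{[T]}b_F(T)\overline{b_{F'}(T)}\,W(D_T/X)=\kappa\,C_F\langle F,F'\rangle\widetilde W(\tfrac32)X^{3/2}+O_{F,F',\eps}(\|W\|X^{10/7+\eps}),
\end{equation}
where $C_F=\prod_p(1-\delta_p)>0$ and $\delta_p$ is given by \eqref{eq:local}.
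\end{theorem}

The Resnikoff--Salda\~na conjecture asserts that $b_F(T)\ll D_T^\eps$ for fundamental $T$. By linearity, Theorem \ref{thm:coeff} shows that the fundamental $b_F(T)$ have a positive mean square for every nonzero cusp form $F$. That they are not all zero is a theorem of Saha \cite{Sa}, refined and extended in \cite{BD,JLS,DS}. The non-vanishing results in those papers come from a single Fourier--Jacobi coefficient of $F$, which in degree two sees only $O(X)$ of the $\asymp X^{3/2}$ classes in \eqref{eq:coeff}.

Without the star, an asymptotic formula of the shape \eqref{eq:coeff} is classical \cite{Maa,BR}. The restriction to fundamental discriminants cannot be imposed by a routine sieve, because too little is known about individual coefficients. For example, there are $\asymp X$ classes with $D_T=4q^2\le X$. The bound $|b_F(T)|^2\ll D_T^{1/2+\eps}$, which is proved in \cite{CMS} under GRH, would still allow these classes to carry all of the mass.

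We now describe the proof, which is unconditional. As in \cite{So1}, we detect fundamental discriminants by M\"obius inversion over square divisors $q^2$ of $D_T$ and separate small $q$ from large $q$. Small $q$ are handled by the equidistribution of horospheres. For large $q$ we extract the square part of the discriminant to obtain a shorter sum of the original type, a device used by Young \cite{Y1,Y2} for quadratic Dirichlet $L$-functions. The Hecke operators on $Sp_4$ do not provide such a reduction, but those on Jacobi forms do. For a fixed index, or a fixed form of half-integral weight, this is familiar (see \cite{Sa}).

The main point is to carry this out for all indices $m\le X^{1/2}$ at once. Deligne's bound suffices up to $q=X^{5/12}$. Beyond that we decompose each Fourier--Jacobi coefficient into eigenforms and apply the spectral large sieve in the variable $q$. This only recovers the trivial bound, and the saving comes from showing that the coefficients of an eigenform cannot concentrate on small discriminants. For this we use the amplifier of \cite{DFI1}, in the manner of Soundararajan's bound for escape of mass \cite{So2}.

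We do not expect the exponent $13/14$ to be optimal. Also, a first moment alone does not improve on the number of nonvanishing twists found in \cite{JLS}. It would be interesting to have a second moment bound strong enough to do so.

\section{Tools}
This section fixes notation and collects the results we take from the literature. All $L$-functions are finite parts, normalized to have center $1/2$. Implied constants may depend on $k,F,F'$ and $\eps$.

\subsection{Siegel eigenforms}
Let $G=Sp_4(\R)$ and $\Gamma=Sp_4(\Z)$, and let $K\cong U(2)$ be the stabilizer of $iI$. For $S$ symmetric and $A\in GL_2^+(\R)$ put
\[
\bn(S)=\begin{pmatrix}I&S\\0&I\end{pmatrix},\qquad\overline\bn(S)=\begin{pmatrix}I&0\\S&I\end{pmatrix},\qquad\bm(A)=\begin{pmatrix}A&0\\0&{}^tA^{-1}\end{pmatrix}.
\]
Let $\Gamma_\infty$ be the group of $\bn(S)$ with $S$ integral, and write $T[A]={}^tATA$. A cusp form $F$ lifts to $\varphi_F(g)=(F|_kg)(iI)$. This function transforms on the right by a character of $K$, it is bounded along with all its right derivatives, and
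\begin{equation}\label{eq:lift}
\varphi_F(\bn(S)\bm(A))=(\det A)^k\sum_Ta_F(T)e^{-2\pi\tr T[A]}e(\tr TS).
\end{equation}
For forms on a congruence subgroup $\Gamma'$, the inner product $\langle F,F'\rangle$ is the mean of $\varphi_F\overline{\varphi_{F'}}$ over $\Gamma'\backslash G$. At level one the usual Petersson product is $\pi^3/270$ times this.

For an eigenform $F$, write the spinor $L$-function as $\sum_n\lambda(n)n^{-s}$, with $\lambda(n)$ real and with Satake parameters $\alpha_p^{\pm1},\beta_p^{\pm1}$. We may take
\begin{equation}\label{eq:Satake}
|\beta_p|=1,\qquad|\alpha_p|=1\ \text{ or }\ \alpha_p=p^{1/2}.
\end{equation}
The second alternative occurs exactly for Saito--Kurokawa lifts \cite{We}. The adjoint $L$-function is the symmetric square of the spinor $L$-function. For non-lifts, $L(1,F,\Ad)$ is finite and positive \cite{PSS}. The action of $T(p)$ is given by \cite{An}
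\begin{equation}\label{eq:Tp}
\lambda(p)b_F(T)=b_F(pT)+p^{-1/2}\sum_Ub_F(T[U]/p)+b_F(T/p).
\end{equation}
Here $U$ runs over the $p+1$ cosets $U\,SL_2(\Z)$ of integral matrices of determinant $p$, and $b_F$ vanishes on non-integral forms.

\subsection{Central values}
The following identity was formulated in \cite{DPSS} and proved by Furusawa and Morimoto.

\begin{lemma}[\cite{FM}]\label{lem:FM}
Let $F$ be an eigenform which is not a Saito--Kurokawa lift, and let $-d<-4$ be fundamental. For every class group character $\Lambda$,
\[
\Big|\sum_{[T]:\,D_T=d}a_F(T)\overline\Lambda(T)\Big|^2=\frac{2^{4k-2}\pi^{2k+1}}{(2k-2)!}\,d^{k-1}\,\frac{L(\frac12,F\times\theta_\Lambda)}{L(1,F,\Ad)}\cdot\frac{\pi^3}{270}\langle F,F\rangle.
\]
\end{lemma}
Averaging over $\Lambda$ gives
\begin{equation}\label{eq:Parseval}
\sum_{[T]:\,D_T=d}|b_F(T)|^2=\frac{\kappa\,\zeta(4)\langle F,F\rangle}{L(1,F,\Ad)}\,d^{1/2}\mathcal L(d).
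\end{equation}

\subsection{Jacobi forms}
Let $\phi=\sum c(n,r)e(n\tau+rz)$ be a Jacobi cusp form of weight $k$ and index $m$. The number $c(n,r)$ depends only on $D=4mn-r^2$ and on $r\bmod 2m$. We write
\[
b_\phi(D,r)=c(n,r)(D/4)^{3/4-k/2},\qquad R_\phi(D)=\sum_{r\bmod2m}|b_\phi(D,r)|^2,\qquad\nu(\phi)=m^{1-k}\|\phi\|^2,
\]
where $\|\phi\|$ is the Petersson norm of \cite{EZ}. By convention $b_\phi(D,r)=0$ unless $D$ is a positive integer congruent to $-r^2$ modulo $4m$.

Let $\mathcal H(m)$ be the set of newforms of weight $2k-2$, trivial character and level dividing $m$. Their normalized eigenvalues $\lambda_f(n)$ are bounded by the divisor function, by Deligne's theorem.

\begin{lemma}[{\cite[\S4]{EZ}, \cite{SZ}}]\label{lem:SZ}
There is an orthogonal decomposition $\phi=\sum_{f\in\mathcal H(m)}\phi_f$ into Jacobi cusp forms of weight $k$ and index $m$ with the following property. For all primes $p\nmid2m$ and all integers $D\ge1$,
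\begin{equation}\label{eq:JacobiHecke}
\lambda_f(p)b_{\phi_f}(D,r)=b_{\phi_f}(p^2D,pr)+p^{-1/2}\leg{-D}pb_{\phi_f}(D,r)+b_{\phi_f}(D/p^2,\bar pr),
\end{equation}
where $\bar p$ is the inverse of $p$ modulo $2m$.
\end{lemma}

\begin{lemma}[\cite{DI}]\label{lem:LS}
For $N\ge1$ and any complex numbers $x_f$,
\[
\sum_{n\le N}\Big|\sum_{f\in\mathcal H(m)}x_f\lambda_f(n)\Big|^2\ll(mN)^\eps(m+N)\sum_f|x_f|^2.
\]
\end{lemma}
This is the dual form of \cite[Theorem 2]{DI}, applied to each level dividing $m$. The harmonic weights are removed by the standard bound $L(1,\mathrm{sym}^2f)\ll m^\eps$.

\subsection{Matrix coefficients}
Let $\Omega\ge0$ be a bi-invariant Laplacian on $K$, and put $a_H=\bm(H^{-1/2}I)$.

\begin{lemma}[\cite{Oh}]\label{lem:Oh}
In any unitary representation of $G$ without nonzero invariant vectors, and for $H\ge1$,
\[
|\langle a_Hv,v'\rangle|\ll_\eps H^{-1+\eps}\|(1+\Omega)^2v\|\,\|(1+\Omega)^2v'\|.
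\]
\end{lemma}
Indeed, \cite[Theorem 1.1]{Oh}, applied to the two positive long roots, gives the bound $O(H^{-1+\eps}\dim\tau\dim\tau')$ for unit vectors of $K$-types $\tau,\tau'$. The lemma follows by Cauchy's inequality, since $\sum_\tau(\dim\tau)^2(1+\Omega(\tau))^{-4}$ converges.

For cusp forms $F_1,F_2$ of weight $k$ on $\Gamma'$, we also have the classical formula
\begin{equation}\label{eq:arch}
\operatorname*{mean}_{g\in\Gamma'\backslash G}\varphi_{F_1}(g\bn(S))\overline{\varphi_{F_2}(g)}=\langle F_1,F_2\rangle\det(I-iS/2)^{-k}.
\end{equation}
To see it, note that in the bounded model of $G/K$ this matrix coefficient is a rotation-invariant holomorphic function, hence a constant.

Finally, let $F$ be an eigenform, let $F'$ have level one, and let $g\in Sp_4(\Q)$. Averaging over $\Gamma\backslash\Gamma g\Gamma$ gives
\begin{equation}\label{eq:spherical}
\langle F|_kg,F'\rangle=\langle F,F'\rangle\prod_p\omega_p(g),
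\end{equation}
where $\omega_p$ is the zonal spherical function on $Sp_4(\Q_p)$ attached to $F$.

\subsection{The \cite{CFKRS} prediction}
The root number of $L(s,F\times\theta_\Lambda)$ is $+1$. The recipe replaces $\mathcal L(d)$ by twice the contribution to the Dirichlet series at $s=1/2$ of the ideals generated by rational integers. At a split, inert or ramified prime, this contribution has the respective Euler factor
\[
A_p^+=\sum_{j\ge0}\frac{\lambda(p^j)^2}{p^j},\qquad A_p^-=\prod_\pm\Big(1-\frac{\alpha_p^{\pm2}}p\Big)^{-1}\Big(1-\frac{\beta_p^{\pm2}}p\Big)^{-1},\qquad A_p^0=\sum_{j\ge0}\frac{\lambda(p^{2j})}{p^j}.
\]
The three types occur with frequencies $\frac p{2(p+1)},\frac p{2(p+1)},\frac1{p+1}$, and the $d$'s have density $\frac12\prod_p(1-p^{-2})$. After extracting $L(1,F,\Ad)$ to make the product converge absolutely, one arrives at
\begin{equation}\label{eq:cF}
c_F=L(1,F,\Ad)\prod_p\frac{1-p^{-1}}{L_p(1,F,\Ad)}\Big(\frac{A_p^++A_p^-}2+\frac{A_p^0}p\Big).
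\end{equation}
We take \eqref{eq:cF} as a definition. The heuristic plays no role in the proofs.

\section{Outline of the method}
We reduce both theorems to three lemmas, which are proved in the remaining sections.

\subsection{Dissection}
Write $D_T=d\,\mathfrak c(T)^2$ with $-d$ fundamental. Let $\aut(T)\in\{2,4,6\}$ be the order of the stabilizer of $T$ in $SL_2(\Z)$. For squarefree $q$ set
\begin{equation}
\Sigma_q(W)=\sum_{[T]:\,q\mid\mathfrak c(T)}\frac2{\aut(T)}\,b_F(T)\overline{b_{F'}(T)}\,W(D_T/X).
\end{equation}
Fundamental $T$ with $D_T>4$ have $\aut(T)=2$. So, for a parameter $Y\ge1$, the left side of \eqref{eq:coeff} is $M_N+M_R$, where
\begin{equation}
M_N=\sum_{q\le Y}\mu(q)\Sigma_q(W),\qquad M_R=\sum_{q>Y}\mu(q)\Sigma_q(W).
\end{equation}

\subsection{Overview of $M_N$}
For any integral binary form $T$, definite or not, let $\one_p(T)=1$ if $-D_T/p^2$ is an integer congruent to $0$ or $1$ modulo $4$, and let $\one_p(T)=0$ otherwise. For positive definite $T$ this detects the condition $p\mid\mathfrak c(T)$. The function $\one_p$ depends only on $T$ modulo $p^2$, also when $p=2$, and it is invariant under $GL_2(\Z_p)$. For squarefree $q$ we expand
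\begin{equation}\label{eq:fourier}
\one_q(T):=\prod_{p\mid q}\one_p(T)=\sum_Sc_q(S)e(\tr TS),
\end{equation}
where $S$ runs over the $q^6$ symmetric matrices with entries in $q^{-2}\Z/\Z$. Define
\begin{equation}
\delta_p=\sum_Sc_p(S)\omega_p(\bn(S)),\qquad\delta(q)=\prod_{p\mid q}\delta_p.
\end{equation}

\begin{lemma}\label{lem:MN}
For squarefree $q$,
\[
\Sigma_q(W)=\kappa\,\delta(q)\langle F,F'\rangle\widetilde W(\tfrac32)X^{3/2}+O(\|W\|q^{5+\eps}X^{1+\eps}).
\]
\end{lemma}

\subsection{Overview of $M_R$}
Let $\rad n$ be the product of the primes dividing $n$. The central estimate of the paper is the following.

\begin{lemma}\label{lem:MR}
For every eigenform $F$ and all $X,Y\ge1$,
\[
\sum_{\substack{[T]:\,D_T\le X\\ \rad\mathfrak c(T)>Y}}|b_F(T)|^2\ll X^\eps\Big(\frac{X^{3/2}}Y+X^{17/12}\Big).
\]
\end{lemma}
The sum of $\mu(q)$ over the divisors $q>Y$ of $\mathfrak c(T)$ is $O(D_T^\eps)$, and it vanishes unless $\rad\mathfrak c(T)>Y$. Cauchy's inequality therefore gives
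\begin{equation}\label{eq:MRbound}
M_R\ll\|W\|X^\eps(X^{3/2}Y^{-1}+X^{17/12}).
\end{equation}

\subsection{Assembling the main term}
Fix $p$ and write
\[
t=p^{-1},\qquad\sigma=1+(\alpha_p+\alpha_p^{-1})(\beta_p+\beta_p^{-1}),\qquad\rho=\lambda(p^2).
\]
Thus $\sigma$ and $\rho$ are the traces of the Satake parameter in the representations of dimensions $5$ and $10$, and $\lambda(p)^2=\rho+\sigma+1$. Define
\begin{align*}
Q^+(u)&=1+(\sigma+1)u-(\rho+\sigma)u^2+(\rho+\sigma)u^4-(\sigma+1)u^5-u^6,\\
Q^-(u)&=(1-u)(1-\sigma u+\rho u^2-\rho u^3+\sigma u^4-u^5),\\
Q^0(u)&=(1+(\sigma+1)u+u^2)\,Q^-(u).
\end{align*}

\begin{lemma}\label{lem:local}
For every eigenform and every prime $p$,
\begin{equation}\label{eq:local}
(1+t+t^2+t^3)(1-\delta_p)=\tfrac12\big(Q^+(t)+Q^-(t)\big)+tQ^0(t).
\end{equation}
We have $\delta_p<1$ and $\delta_p\ll p^{-2}$. If $F$ is not a lift, then $A_p^\bullet=Q^\bullet(t)L_p(1,F,\Ad)$ for $\bullet\in\{+,-,0\}$.
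\end{lemma}

Lemma \ref{lem:local} shows that $C_F>0$ and that $\sum_{q\le Y}\mu(q)\delta(q)=C_F+O(Y^{-1+\eps})$. By Lemma \ref{lem:MN} and \eqref{eq:MRbound}, the sum $M_N+M_R$ differs from the main term of \eqref{eq:coeff} by
\[
\ll\|W\|(XY)^\eps\big(XY^6+X^{3/2}Y^{-1}+X^{17/12}\big).
\]
The choice $Y=X^{1/14}$ proves Theorem \ref{thm:coeff}.

Now apply Theorem \ref{thm:coeff} with $F'=F$ and the weight $x^{-1/2}W(x)$, and use \eqref{eq:Parseval}. This gives \eqref{eq:moment} with the constant $L(1,F,\Ad)\,C_F/\zeta(4)$. Multiplying \eqref{eq:local} by $1-t$ shows that this constant equals $c_F$.

Finally, $\mathcal L(d)\ge0$ for $d>4$ by \eqref{eq:Parseval}. We may therefore bound the indicator function of $(1,2]$ above and below by smooth functions with transitions of length $\Delta$. This evaluates the sum over $X<d\le2X$ with an error $O(X\Delta+X^{13/14+\eps}\Delta^{-18})$. Taking $\Delta=X^{-1/266}$ and summing over dyadic intervals gives \eqref{eq:sharp}.

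Lemma \ref{lem:MR} is proved in Section \ref{sec:MR}, Lemma \ref{lem:MN} in Section \ref{sec:MN}, and Lemma \ref{lem:local} in Section \ref{sec:local}. The last of these sections is independent of the other two.

\section{Estimating $M_R$}\label{sec:MR}
In this section and the next, $H=X^{1/2}$. Let
\[
\phi_m=\sum_{n,r}a_F([m,r,n])e(n\tau+rz)
\]
be the $m$-th Fourier--Jacobi coefficient of $F$. Thus $b_F(T)=b_{\phi_m}(D_T,r)$ for $T=[m,r,n]$.

\subsection{Mean square bounds}
We need two estimates of Hecke's type. The second is also contained in \cite{KS}.

\begin{lemma}\label{lem:Hecke}
For a Jacobi cusp form $\phi$ of weight $k$ and index $m$, and for $Z>0$,
\begin{equation}\label{eq:Hecke}
\sum_{D\le Z}R_\phi(D)\ll_k(Z+m)\nu(\phi).
\end{equation}
For $L\ge1$ we have
\begin{equation}\label{eq:KS}
\sum_{m\le L}\nu(\phi_m)\ll L.
\end{equation}
\end{lemma}

\begin{proof}
Write $\tau=u+iv$. The theta components of $\phi$ are
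\[
\xi_r(\tau)=\sum_Db_\phi(D,r)(D/4)^{k/2-3/4}e(D\tau/4m).
\]
The function $v^{k-1/2}\sum_r|\xi_r(\tau)|^2$ is $SL_2(\Z)$-invariant. Its integral over the modular surface is $\asymp m^{1/2}\|\phi\|^2$, by \cite[Theorem 5.3]{EZ}. The region $0\le u\le1$, $v>m/Z$ meets each orbit $O(1+Z/m)$ times \cite[Lemma 2.10]{Iw}. Integrating over this region gives
\[
\sum_DR_\phi(D)D^{k-3/2}\int_{m/Z}^\infty e^{-\pi Dv/m}v^{k-5/2}\,dv\ll(1+Z/m)\,m^{1/2}\|\phi\|^2.
\]
For $D\le Z$ the integral is $\gg(m/D)^{k-3/2}$, which proves \eqref{eq:Hecke}.

Next, $F\left(\begin{smallmatrix}\tau'&z\\z&\tau\end{smallmatrix}\right)=\sum_m\phi_m(\tau,z)e(m\tau')$. Put $y=\operatorname{Im}z$ and take $\operatorname{Im}\tau'=y^2/v+1/L$. Since $\varphi_F$ is bounded, Parseval's identity in $\operatorname{Re}\tau'$ gives
\[
\sum_m|\phi_m(\tau,z)|^2v^ke^{-4\pi my^2/v}e^{-4\pi m/L}\ll L^k.
\]
Integration over a fundamental domain for the Jacobi group yields $\sum_{m\le L}\|\phi_m\|^2\ll L^k$. Now \eqref{eq:KS} follows by partial summation.
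\end{proof}

A reduced form $[m,r,n]$ has $|r|\le m\le n$ and $3mn\le D_T$. In particular $m\le H$ when $D_T\le X$. Using reduced representatives as in \cite{Ko}, we deduce from Lemma \ref{lem:Hecke} that
\begin{equation}\label{eq:smallmin}
\sum_{[T]:\,D_T\le X,\ \min T\le L}|b_F(T)|^2\ll XL\qquad(1\le L\le H).
\end{equation}
The case $L=H$ bounds the sum over all classes with $D_T\le X$.

\subsection{Extracting squares}
Let $q_m(D)$ be the largest integer coprime to $2m$ whose square divides $D$.

\begin{lemma}\label{lem:Jacobi}
Let $\phi$ be a Jacobi cusp form of weight $k$ and index $m$, and let $X,Y\ge1$. If $(q,2m)=1$, then
\begin{equation}\label{eq:oneq}
\sum_{D\le X,\ q^2\mid D}R_\phi(D)\ll q^\eps(Xq^{-2}+m)\nu(\phi).
\end{equation}
If $m\le H$, then
\begin{equation}\label{eq:allq}
\sum_{D\le X,\ q_m(D)>Y}R_\phi(D)\ll X^\eps(XY^{-1}+X^{11/12})\nu(\phi).
\end{equation}
The implied constants depend only on $k$ and $\eps$.
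\end{lemma}

\begin{proof}
Fix $p\nmid2m$ and put $x_j=b_{\phi_f}(p^{2j}D,p^jr)$ for $j\ge-1$. By \eqref{eq:JacobiHecke} we have $x_{j+1}=\lambda_f(p)x_j-x_{j-1}$ for $j\ge1$. Using \eqref{eq:JacobiHecke} once more to find $x_1$, we obtain
\[
x_j=\lambda_f(p^j)x_0-\lambda_f(p^{j-1})\Big(p^{-1/2}\leg{-D}px_0+x_{-1}\Big)\qquad(j\ge1).
\]
Apply this at each prime dividing $q$, and then sum over $f$. For $(q,2m)=1$ the result is
\begin{equation}\label{eq:extract}
b_\phi(q^2D,qr)=\sum_{uv\mid q}\frac{\mu(uv)}{\sqrt u}\leg{-D}u\sum_f\lambda_f\Big(\frac q{uv}\Big)b_{\phi_f}(D/v^2,\bar vr).
\end{equation}
The inner sum is a coefficient of the Jacobi form $\phi'=\sum_f\lambda_f(q/uv)\phi_f$. Orthogonality and Deligne's bound give $\nu(\phi')\ll q^\eps\nu(\phi)$. So \eqref{eq:oneq} follows from Cauchy's inequality and \eqref{eq:Hecke}, applied to $\phi'$ with $Z=X/q^2$.

We turn to \eqref{eq:allq}, where by \eqref{eq:Hecke} we may suppose that $X$ is large. The terms with $Y<q_m(D)\le X^{5/12}$ are acceptable, by summing \eqref{eq:oneq} over $q$. Every remaining $D$ has the form $q^2d$ with $q\le H$, $(q,2m)=1$, and
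\[
d\in\mathcal D:=\{d\le X^{1/6}:\ q_m(d)=1\}.
\]
For such $d$, only $v=1$ contributes to \eqref{eq:extract}. Hence
\[
|b_\phi(q^2d,qr)|^2\ll X^\eps\sum_{u\mid q}\frac1u\Big|\sum_f\lambda_f(q/u)\,b_{\phi_f}(d,r)\Big|^2.
\]
For fixed $u,d,r$ we sum over $q/u\le H$ by Lemma \ref{lem:LS}. Since $m\le H$, the remaining terms contribute
\begin{equation}\label{eq:afterLS}
\ll X^\eps H\sum_f\sum_{d\in\mathcal D}R_{\phi_f}(d).
\end{equation}

At this point \eqref{eq:Hecke} alone would give no saving, so we amplify. For $p\nmid2m$, the relation \eqref{eq:JacobiHecke} at $(p^2d,pr)$ reads
\[
b_{\phi_f}(d,r)=\lambda_f(p)b_{\phi_f}(p^2d,pr)-b_{\phi_f}(p^4d,p^2r).
\]
Consequently $R_{\phi_f}(d)\le5\big(R_{\phi_f}(p^2d)+R_{\phi_f}(p^4d)\big)$. Average this inequality over the primes $p\le X^{1/12}$ not dividing $2m$, of which there are $\gg X^{1/12}/\log X$. The integers $p^2d$ and $p^4d$ that arise are at most $H$. They are all distinct, because $q_m$ takes the values $p$ and $p^2$ on them. Thus \eqref{eq:Hecke} gives
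\[
\sum_{d\in\mathcal D}R_{\phi_f}(d)\ll X^{-1/12+\eps}\sum_{D\le H}R_{\phi_f}(D)\ll X^{5/12+\eps}\nu(\phi_f).
\]
Since $\sum_f\nu(\phi_f)=\nu(\phi)$, the expression \eqref{eq:afterLS} is $O(X^{11/12+\eps}\nu(\phi))$.
\end{proof}

\subsection{Primes dividing the index}
Lemma \ref{lem:Jacobi} does not see square factors of $D_T$ at primes dividing $m$. We deal with them by changing the representative of the class. Write $\cont T=\gcd(m,r,n)$. Let $\mathcal E(X,Y)$ be the set of classes with $D_T\le X$ for which there is an odd squarefree $q>Y$ with $q^2\mid D_T$ and $(q,\cont T)=1$.

\begin{lemma}\label{lem:primitive}
For $X\ge1$ and $Y>0$,
\[
\sum_{[T]\in\mathcal E(X,Y)}|b_F(T)|^2\ll X^\eps(X^{3/2}Y^{-1}+X^{17/12}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:smallmin} and monotonicity in $Y$, we may assume that $X$ is large and $1\le Y\le X^{1/12}$. For each class fix an admissible $q$ and a reduced representative $[m,r,n]$. The classes with $m\le H/Y$ are acceptable by \eqref{eq:smallmin}.

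Suppose that $q>YX^{1/4}$. If a prime $p$ divides both $q$ and $m$, then $p\mid r$ and hence $p\nmid n$. From $p^2\mid4mn-r^2$ we then get $p^2\mid m$. Therefore $(q,m)\le m^{1/2}\le X^{1/4}$, and so $q_m(D_T)\ge q/(q,m)>Y$. These classes are acceptable by \eqref{eq:allq} and \eqref{eq:KS}.

It remains to treat the classes with $Y<q\le YX^{1/4}$ and $H/(2V)<m\le H/V$, where $V$ is a power of two in $[1,Y]$. For these, $n\le X/m<2HV$. Consider the values
\[
m'=mj^2+rj+n,\qquad1\le j\le J:=VX^\eps,
\]
all of which are at most $L:=4HVX^{2\eps}$. Modulo each prime dividing $q$, this polynomial in $j$ is nonzero and so has at most two roots. Let $s$ be the number of prime factors of $q$. Since $q$ is odd, inclusion--exclusion shows that $(m',q)=1$ for at least $3^{-s}J-O(3^s)\ge V$ values of $j$.

Completing $(j,1)$ to a positively oriented basis of $\Z^2$ gives a form $[m',r',n']$ in the class of $T$, with $r'$ determined modulo $2m'$. Two vectors that give the same pair $(m',r')$ differ by an automorph of $T$, so each pair arises at most six times. Moreover $(m',r',D_T)$ determines the class. The classes under consideration therefore contribute at most
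\[
\frac6V\sum_{\substack{Y<q\le YX^{1/4}\\q\text{ odd}}}\ \sum_{\substack{m'\le L\\(m',q)=1}}\ \sum_{\substack{D\le X\\q^2\mid D}}R_{\phi_{m'}}(D)\ll\frac{X^\eps}V\Big(\frac{LX}Y+L^2YX^{1/4}\Big),
\]
by \eqref{eq:oneq} and \eqref{eq:KS}. This is $\ll X^{5\eps}(X^{3/2}/Y+VYX^{5/4})$. As $VY\le X^{1/6}$, summing over $V$ completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:MR}}
We still have to allow for primes dividing the content. Call a finite set $\mathcal A$ of classes \emph{$p$-closed} if, whenever it contains $T$, it contains all the integral forms among $T/p$ and $T[U]/p$. We claim that for such a set
\begin{equation}\label{eq:closed}
\sum_{[T]\in\mathcal A}|b_F(pT)|^2\le Cp\sum_{[T]\in\mathcal A}|b_F(T)|^2,
\end{equation}
with $C$ absolute.

Taking adjugates matches the solutions of $T[U]=pT'$ with those of $T'[U']=pT$. Since $2\le\aut\le6$, a given class $[T']$ therefore occurs as $T[U]/p$ for at most $3(p+1)$ pairs $([T],U)$. By Cauchy's inequality,
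\[
\sum_{[T]\in\mathcal A}\Big|\sum_Ub_F(T[U]/p)\Big|^2\le3(p+1)^2\sum_{[T]\in\mathcal A}|b_F(T)|^2.
\]
Also $|\lambda(p)|\le4p^{1/2}$ by \eqref{eq:Satake}. The claim now follows from \eqref{eq:Tp}.

For squarefree $\ell\le H$, let $\mathcal A_\ell$ consist of the classes in $\mathcal E(X/\ell^2,Y/(2\ell))$ that admit a $q$ coprime to $\ell$. This set is $p$-closed for each $p\mid\ell$, because the operations involved are invertible at the primes dividing $q$. The same holds for its dilates by integers coprime to $p$. Applying \eqref{eq:closed} once for each $p\mid\ell$ gives
\[
\sum_{[T]\in\mathcal A_\ell}|b_F(\ell T)|^2\ll\ell^{1+\eps}\sum_{[T]\in\mathcal A_\ell}|b_F(T)|^2.
\]

Now suppose that $D_T\le X$ and $\rad\mathfrak c(T)>Y$, and put $\ell=\rad\cont T$. The product of the odd primes dividing $\mathfrak c(T)$ but not $\ell$ exceeds $Y/(2\ell)$, so $T/\ell\in\mathcal A_\ell$. By Lemma \ref{lem:primitive}, the sum in Lemma \ref{lem:MR} is
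\[
\ll X^\eps\sum_{\ell\le H}\ell\Big(\frac{X^{3/2}}{\ell^3}\cdot\frac\ell Y+\frac{X^{17/12}}{\ell^{17/6}}\Big)\ll X^{2\eps}\Big(\frac{X^{3/2}}Y+X^{17/12}\Big).
\]
This proves the lemma. \qed

\section{Evaluating $M_N$}\label{sec:MN}

\subsection{Restricting the Fourier expansion}
For squarefree $q$ define
\[
F_q(Z)=\sum_T\one_q(T)a_F(T)e(\tr TZ)=\sum_Sc_q(S)F(Z+S).
\]

\begin{lemma}\label{lem:Fq}
The function $F_q$ is a cusp form for the Siegel congruence subgroup $\Gamma_0(q^4)$, whose index in $\Gamma$ is $O(q^{12+\eps})$. We have
\[
\langle F_q,F'\rangle=\delta(q)\langle F,F'\rangle,\qquad\langle F_q,F_q\rangle\ll q^{-2+\eps}.
\]
The lift $\varphi_{F_q}$ and its first right derivatives are $O(q^3)$.
\end{lemma}

\begin{proof}
Let $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Gamma$ with $q^4\mid C$, and put $S'={}^tDSD$. Using $A\,{}^tD=I+B\,{}^tC$, we find that
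\[
\bn(S)\gamma\bn(-S')=\begin{pmatrix}A+SC&B-B\,{}^tCSD-SCS'\\C&D-CS'\end{pmatrix}\in\Gamma.
\]
The matrix $D$ is invertible modulo $q^2$, so the map $S\mapsto S'$ permutes the $S$'s and preserves $c_q$. Thus $F_q|_k\gamma=F_q$. The index is $q^{12}\prod_{p\mid q}(1+p^{-1})(1+p^{-2})$.

The formula for $\langle F_q,F'\rangle$ follows from \eqref{eq:spherical} and the Chinese remainder theorem. Translations are unitary, and $\one_q$ is real and idempotent. Hence $\langle F_q,F_q\rangle=\langle F_q,F\rangle=\delta(q)\langle F,F\rangle$, which is $O(q^{-2+\eps})$ by Lemma \ref{lem:local}. The last assertion holds because $\sum_S|c_q(S)|\le q^3$, by Cauchy's inequality and Parseval's identity.
\end{proof}

\subsection{Equidistribution of horospheres}
Let $\Gamma_\infty\subset\Gamma'\subset\Gamma$, with $\Gamma'$ of finite index. Let $\Phi$ be a smooth function on $\Gamma'\backslash G$ that is bounded along with its right derivatives. We write $[\Phi]$ for its mean, $\mathcal S(\Phi)^2$ for the mean of $|(1+\Omega)^2\Phi|^2$, and $\Lip(\Phi)$ for the supremum of its first right derivatives along a fixed basis of the Lie algebra. Put
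\[
\Phi_0(A)=\int_{[0,1]^3}\Phi(\bn(S)\bm(A))\,dS.
\]
The next lemma is proved by Margulis's thickening argument (see \cite{KM}). We need to keep track of both the level and the height in the cusp.

\begin{lemma}\label{lem:equi}
Fix $\eta\in C_c^4(GL_2^+(\R))$ and a Haar measure $dB$ on this group. Suppose $h\in SL_2(\R)$ maps $i$ into the standard fundamental domain for $SL_2(\Z)$, and let $V=\operatorname{Im}(hi)$. Then
\[
\int\eta(B)\Phi_0(H^{-1/2}hB)\,dB=[\Phi]\int\eta+O\big(H^{-1}\Lip(\Phi)+H^{-1+\eps}V[\Gamma:\Gamma']^{1/2}\mathcal S(\Phi)\big).
\]
\end{lemma}

\begin{proof}
The elements $\bn(S)\bm(A)\overline\bn(U)$ form an open subset of $G$, on which Haar measure may be written $dg=(\det A)^{-3}dS\,dA\,dU$. Fix a smooth compactly supported $\eta_1(U)$ of integral one. Define
\[
\psi(\bn(S)\bm(hB)\overline\bn(U))=(\det B)^3\eta(B)\eta_1(U),\qquad\Psi(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma'}\psi(\gamma g),
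\]
with $\psi=0$ off the open set. We have $\overline\bn(U)a_H=a_H\overline\bn(U/H)$, so unfolding gives
\[
\int_{\Gamma'\backslash G}\Psi(g)\Phi(ga_H)\,dg=\int\eta(B)\Phi_0(H^{-1/2}hB)\,dB+O(H^{-1}\Lip(\Phi)).
\]
Apply Lemma \ref{lem:Oh} to the orthogonal complement of the constants in $L^2(\Gamma'\backslash G,dg)$. It shows that the left side equals
\[
[\Phi]\int\eta+O\big(H^{-1+\eps}[\Gamma:\Gamma']^{1/2}\mathcal S(\Phi)\,\|(1+\Omega)^2\Psi\|_{L^2(dg)}\big).
\]

We must show that the last norm is $O(V)$. The function $\psi$ is a left translate of a fixed function, so its right derivatives of order at most four are $O(1)$. Its support in $\Gamma_\infty\backslash G$ has volume $O(1)$. By Cauchy's inequality, it is enough to prove that for $g\in\operatorname{supp}\psi$,
\begin{equation}\label{eq:mult}
\#\{\gamma\in\Gamma_\infty\backslash\Gamma:\ \gamma g\in\operatorname{supp}\psi\}\ll V^2.
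\end{equation}

Let $h_0=\diag(V^{1/2},V^{-1/2})$. Every element of $\operatorname{supp}\psi$ has the form $\bn(S)\bm(h_0)g_0$ with $g_0$ in a fixed compact set. For $x,y\in\Z^2$ we have
\[
(x,y)\,\bn(S)\bm(h_0)=(xh_0,(xS+y)h_0^{-1}).
\]
It follows that every nonzero vector of the lattice $\Z^4g$ has length $\gg V^{-1/2}$.

The coset $\Gamma_\infty\gamma$ is determined by the last two rows $v_1,v_2$ of $\gamma g$. These are symplectically orthogonal and extend to a basis of $\Z^4g$. If $\gamma g\in\operatorname{supp}\psi$, then $|v_1|\asymp V^{-1/2}$ and $|v_2|\ll V^{1/2}$. By the lower bound on lengths there are $O(1)$ choices for $v_1$.

Fix $v_1$, and let $v_1^\perp$ be its symplectic complement. On the Euclidean plane $v_1^\perp/\R v_1$ the symplectic form is the area form, so the image of $\Z^4g\cap v_1^\perp$ in this plane has covolume one. A plane lattice of covolume one has $O(1+R^2)$ primitive vectors of length at most $R$. This leaves $O(V)$ choices for the image of $v_2$. Each of them has $O(1+V^{1/2}/|v_1|)=O(V)$ lifts of length $O(V^{1/2})$, which proves \eqref{eq:mult}.
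\end{proof}

\subsection{Proof of Lemma \ref{lem:MN}}
We first treat weights of the form
\begin{equation}\label{eq:conv}
W_1(x)=\int\eta(B)(\det B)^3\,W_0\big((\det B)^2x\big)\,dB,
\end{equation}
with $\eta$ as in Lemma \ref{lem:equi} and $W_0$ smooth, real and supported in $[1/2,3]$. Note that $\widetilde W_1(3/2)=\widetilde W_0(3/2)\int\eta$.

Normalize Haar measure $dh$ so that $SL_2(\Z)\backslash SL_2(\R)$ has volume one. On positive definite real matrices, let $w_0(T)$ be $W_0(4\det T)$ times a fixed bump function of $T/\sqrt{\det T}$, scaled so that
\begin{equation}\label{eq:w0}
\int_{SL_2(\R)}w_0(T[h])\,dh=2W_0(4\det T).
\end{equation}
In the coordinates $T=\frac sv\left(\begin{smallmatrix}1&u\\u&u^2+v^2\end{smallmatrix}\right)$, Lebesgue measure on the three entries is $dT=2s^2v^{-2}ds\,du\,dv$. Also \eqref{eq:w0} says that $\frac3\pi\iint w_0\,v^{-2}du\,dv=W_0(4s^2)$. Hence
\begin{equation}\label{eq:intw0}
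\int w_0(T)\,dT=\frac\pi{24}\widetilde W_0(\tfrac32).
\end{equation}

Define $w$, $\hat w$ and $\Phi$ by
\begin{gather*}
w(T)=w_0(T)(\det T)^{3/2-k}e^{4\pi\tr T}=\int\hat w(S)e(\tr TS)\,dS,\\
\Phi(g)=\varphi_{F_q}(g)\,\overline{\int\hat w(S)\varphi_{F'}(g\bn(S))\,dS}.
\end{gather*}
By Lemma \ref{lem:Fq}, $\Phi$ is a function on $\Gamma_0(q^4)\backslash G$. From \eqref{eq:lift} and the relation $\bm(A)\bn(S)=\bn(AS\,{}^tA)\bm(A)$ we obtain
\begin{equation}\label{eq:Phi0}
\Phi_0(A)=(\det A)^3\sum_T\one_q(T)b_F(T)\overline{b_{F'}(T)}\,w_0(T[A]).
\end{equation}
To compute the mean of $\Phi$ we use Siegel's gamma integral,
\[
\det(I-iS/2)^{-k}=\frac{(4\pi)^{2k}}{\sqrt\pi\,\Gamma(k)\Gamma(k-\frac12)}\int_{T>0}(\det T)^{k-3/2}e^{-4\pi\tr T}e(\tr TS)\,dT.
\]
By the duplication formula, the constant in front is $24\kappa/\pi$. So \eqref{eq:arch}, \eqref{eq:intw0} and Lemma \ref{lem:Fq} give
\begin{equation}\label{eq:mean}
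[\Phi]=\kappa\,\delta(q)\langle F,F'\rangle\widetilde W_0(\tfrac32).
\end{equation}

The adjoint action of $\bn(S)$ is quadratic in $S$. The second factor of $\Phi$ and its right derivatives of order at most four are therefore
\[
\ll\int|\hat w(S)|(1+|S|)^8\,dS\ll\|W_0\|_{C^{12}}.
\]
The first factor transforms by a character of $K$. Hence Lemma \ref{lem:Fq} yields
\[
\Lip(\Phi)\ll q^3\|W_0\|_{C^{12}},\qquad\mathcal S(\Phi)\ll q^{-1+\eps}\|W_0\|_{C^{12}}.
\]
The error term in Lemma \ref{lem:equi} is thus $O(H^{-1+\eps}Vq^{5+\eps}\|W_0\|_{C^{12}})$.

We now integrate the left side of Lemma \ref{lem:equi} over $h\in SL_2(\Z)\backslash SL_2(\R)$. By \eqref{eq:Phi0} and \eqref{eq:w0}, the integral unfolds to $H^{-3}\Sigma_q(W_1)$. For $B$ in the support of $\eta$ and $T$ a positive definite integral form, we have $\tr T[hB]\gg V$. The integrand therefore vanishes for $V>C'H$, with $C'$ a constant. That region has measure $O(1/H)$, while the integral of $V$ over its complement is $O(\log H)$. Using \eqref{eq:mean}, we conclude that
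\begin{equation}\label{eq:W1}
\Sigma_q(W_1)=\kappa\,\delta(q)\langle F,F'\rangle\widetilde W_1(\tfrac32)H^3+O(H^{2+\eps}q^{5+\eps}\|W_0\|_{C^{12}}).
\end{equation}

It remains to express $W$ in terms of weights \eqref{eq:conv}. For any weight put $W^\flat(u)=e^{3u/2}W(e^u)$. Then \eqref{eq:conv} says that $W_1^\flat=\omega*W_0^\flat$, where $\omega$ is the push-forward of $\eta$ under $B\mapsto-2\log\det B$. Every $\omega\in C_c^4(\R)$ arises in this way.

Let $\omega_1(u)=\chi(u)\max(u,0)^5/5!$, where $\chi$ is a smooth cutoff equal to $1$ near $0$. Then $\omega_1\in C_c^4(\R)$, and its sixth derivative is the Dirac mass at $0$ plus a function $\omega_2\in C_c^\infty(\R)$. Hence
\[
W^\flat=\omega_1*(W^\flat)^{(6)}-\omega_2*W^\flat.
\]
Applying \eqref{eq:W1} to each of the two terms proves Lemma \ref{lem:MN}. \qed

\section{Proof of Lemma \ref{lem:local}}\label{sec:local}

\subsection{Part 1}
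We begin by expressing $\delta_p$ in terms of the values
\[
\omega_{ij}=\omega_p(\diag(p^i,p^j,p^{-i},p^{-j})),\qquad i\ge j\ge0.
\]
If the two elementary divisors of $S$ over $\Z_p$ have denominators $p^i$ and $p^j$, then $\omega_p(\bn(S))=\omega_{ij}$.

Consider the following lattices of forms $[m,r,n]$:
\[
\mathcal V_0=\{p\mid m,\ p\mid r,\ p\mid n\},\qquad\mathcal V_1=\{p\mid r,\ p^2\mid n\},\qquad\mathcal V_2=\mathcal V_0\cap\mathcal V_1.
\]
Choose $U_0,\dots,U_p\in SL_2(\Z)$ whose second columns represent $\mathbb P^1(\mathbb F_p)$. We claim that
\begin{equation}\label{eq:lattices}
\one_p(T)=\one_{\mathcal V_0}(T)+\sum_{a=0}^p\big(\one_{\mathcal V_1}(T[U_a])-\one_{\mathcal V_2}(T[U_a])\big).
\end{equation}
Both sides equal $1$ on $\mathcal V_0$, and both vanish if $p\nmid D_T$. In the remaining case $T$ has exactly one zero in $\mathbb P^1(\mathbb F_p)$, and only the corresponding $a$ can contribute. For that $a$ we have $T[U_a]=[m,r,n]$ with $p\mid r$, $p\mid n$ and $p\nmid m$. Then $\one_p(T)=1$ if and only if $p^2\mid n$. For $p=2$ this is because $(r/2)^2-mn\equiv2,3\pmod4$ when $n\equiv2\pmod4$. This proves \eqref{eq:lattices}.

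Write $S=\left(\begin{smallmatrix}x&y\\y&z\end{smallmatrix}\right)$, so that $\tr TS=mx+ry+nz$. The function $\one_{\mathcal V_i}$ is the average of $e(\tr TS)$ over the annihilator of $\mathcal V_i$. For $i=0,1,2$, this annihilator consists of the $(x,y,z)$ modulo $\Z^3$ whose denominators divide $(p,p,p)$, $(1,p,p^2)$ and $(p,p,p^2)$ respectively. Let $E_i$ be the average of $\omega_p(\bn(S))$ over it.

Over $\mathbb F_p$ there are $1$, $p^2-1$ and $p^3-p^2$ symmetric matrices of ranks $0$, $1$ and $2$. When $z$ has denominator exactly $p^2$, the matrix $S$ is equivalent to $\diag(x-y^2/z,z)$, and $y^2/z\in\Z_p$. These observations give
\begin{align*}
E_0&=t^3+(t-t^3)\omega_{10}+(1-t)\omega_{11},\\
E_1&=t^3+t^2(1-t)\omega_{10}+t(1-t)\omega_{11}+(1-t)\omega_{20},\\
E_2&=tE_0+t(1-t)\omega_{20}+(1-t)^2\omega_{21}.
\end{align*}
By \eqref{eq:lattices} we have $\delta_p=E_0+(p+1)(E_1-E_2)$, which rearranges to
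\begin{equation}\label{eq:deltaomega}
\frac{1-\delta_p}{1-t}=1+t-t^3-\frac{1-t^2}t(\omega_{20}-\omega_{21})-\omega_{11}-t(1-t^2)\omega_{10}.
\end{equation}

Put $\Pi=1+t+t^2+t^3$. Macdonald's formula \cite{Mac} states that
\[
\omega_{10}=\frac{t^2P_{10}}\Pi,\qquad\omega_{11}=\frac{t^3P_{11}}\Pi,\qquad\omega_{20}=\frac{t^4P_{20}}\Pi,\qquad\omega_{21}=\frac{t^5P_{21}}{(1+t)\Pi},
\]
where $P_\mu$ is the Hall--Littlewood polynomial of $SO_5(\mathbb C)$ evaluated at the Satake parameter. Explicitly,
\[
P_\mu=\sum_J(-t)^{|J|}\chi_{\mu-\sum_{\alpha\in J}\alpha}.
\]
Here $J$ runs over the subsets of those positive roots $e_1,e_2,e_1\pm e_2$ that are not orthogonal to $\mu$, and $\chi_\mu$ is defined for all weights by Weyl's character formula. We have
\[
\chi_{10}=\sigma,\qquad\chi_{11}=\rho,\qquad\chi_{20}=\sigma^2-\rho-1,\qquad\chi_{21}=\sigma\rho-\rho-\sigma.
\]
Moving each weight into the dominant chamber gives
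\begin{gather*}
P_{10}=\sigma-t^2,\qquad P_{11}=\rho-t\sigma-t,\qquad P_{20}=\chi_{20}-t\rho,\\
P_{21}=\chi_{21}-t(\chi_{20}+\rho+\sigma)+t^2+t^3.
\end{gather*}
In particular,
\[
(1+t)P_{20}-tP_{21}=(1+t+t^2)(\sigma^2-\rho)-t\sigma\rho+t(1+t)\sigma-\Pi-t^4.
\]
Substituting into \eqref{eq:deltaomega}, we obtain
\begin{align*}
\frac{\Pi(1-\delta_p)}{1-t}&=(1+t-t^3)\Pi-t^3(1-t)\big((1+t)P_{20}-tP_{21}\big)-t^3P_{11}-t^3(1-t^2)P_{10}\\
&=1+2t+2t^2+2t^3+t^4-t^6-t^7-t^8\\
&\qquad-(t^3-t^5-t^6)\sigma-t^6\rho-(t^3-t^6)\sigma^2+(t^4-t^5)\sigma\rho.
\end{align*}
On the other hand, the right side of \eqref{eq:local} divided by $1-t$ is
\[
\Pi+t^4-\rho t^3+\sigma t^4+t\big(1+(\sigma+1)t+t^2\big)(1-\sigma t+\rho t^2-\rho t^3+\sigma t^4-t^5).
\]
This expands to the same polynomial, which proves \eqref{eq:local}.

\subsection{Part 2}
We now identify the polynomials $Q^\bullet$. Let $\gamma_1,\dots,\gamma_4$ denote $\alpha_p^{\pm1},\beta_p^{\pm1}$, and put
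\[
P(u)=\prod_i(1-\gamma_iu),\qquad\Delta(u)=\prod_{i\le j}(1-\gamma_i\gamma_ju).
\]
Thus $\sum_j\lambda(p^j)u^j=1/P(u)$ and $\Delta(t)=L_p(1,F,\Ad)^{-1}$.

The exterior square of the spin representation is the sum of the trivial and the $5$-dimensional representations. The exterior square of the latter is the adjoint representation. Therefore
\begin{equation}\label{eq:Qminus}
Q^-(u)=\prod_{i<j}(1-\gamma_i\gamma_ju),\qquad Q^0(u)=\tfrac12\big(P(\sqrt u)+P(-\sqrt u)\big)Q^-(u).
\end{equation}
We also claim that, as power series,
\begin{equation}\label{eq:Qplus}
Q^+(u)=\Delta(u)\sum_{j\ge0}\lambda(p^j)^2u^j.
\end{equation}

It suffices to prove this for generic $\alpha_p,\beta_p$. Then $\lambda(p^j)$ is a linear combination of the $\gamma_i^j$, so the right side of \eqref{eq:Qplus} is a polynomial $N(u)$. This linear combination defines $\lambda(p^j)$ for all $j\in\Z$. Since $u^4P(1/u)=P(u)$, it vanishes at $j=-1,-2,-3$ and satisfies $\lambda(p^{-4-j})=-\lambda(p^j)$. The rational function $N/\Delta$ is therefore multiplied by $-u^4$ under $u\mapsto1/u$. As $u^{10}\Delta(1/u)=\Delta(u)$, it follows that
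\[
u^6N(1/u)=-N(u).
\]
So $N$ is determined by its first three coefficients. The exterior square of the adjoint representation has character $\chi_{21}+\chi_{11}=\sigma\rho-\sigma$. These coefficients are thus
\[
1,\qquad\lambda(p)^2-\rho=\sigma+1,\qquad\rho^2-\rho\lambda(p)^2+\sigma\rho-\sigma=-\rho-\sigma,
\]
which proves \eqref{eq:Qplus}. If $F$ is not a lift, then setting $u=t$ in \eqref{eq:Qminus} and \eqref{eq:Qplus} gives $Q^\bullet(t)=\Delta(t)A_p^\bullet$ in all three cases.

For any eigenform, \eqref{eq:Satake} shows that the real quantities $P(\pm\sqrt u)$ and $\Delta(u)$ are positive for $0<u<t$, and that $Q^-(t)>0$. Letting $u$ increase to $t$ in \eqref{eq:Qminus} and \eqref{eq:Qplus} gives $Q^0(t)\ge0$ and $Q^+(t)\ge0$. Hence $\delta_p<1$ by \eqref{eq:local}.

Finally, \eqref{eq:Satake} gives $\sigma\ll t^{-1/2}$ and $\rho\ll t^{-1}$. Thus $Q^+(t)+Q^-(t)=2+O(t^2)$ and $Q^0(t)=1+O(t)$. Inserting these into \eqref{eq:local} yields $\delta_p\ll t^2$, and the proof is complete. \qed

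\end{document}
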